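# Stark Resonance Widths of Many-Electron Atoms and Molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ionization of an atom or molecule with $N\ge2$ electrons and fixed nuclei by a weak static electric field. All Coulomb interactions and the Pauli principle are kept. We assume an inequality between successive ionization energies and mild non-degeneracy conditions.

We compute the leading asymptotics of the exponentially small width of the Stark resonance, including the prefactor. The result is the tunnelling formula of the physics literature, with the one-electron orbital replaced by the Dyson orbital of the correlated bound state. For the ground states of helium, $\mathrm H^-$ and $\mathrm H_2$ we verify all hypotheses and show that the prefactor is positive.

## 1. Introduction

We consider the Stark Hamiltonian
$$H_\varepsilon=H-\varepsilon\sum_{j=1}^Nz_j,\qquad H=\sum_{j=1}^N\Big(-\tfrac12\Delta_j+V(x_j)\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\tag{1.1}$$
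on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$. Here $z_j$ is the first coordinate of $x_j$, and $V$ is the Coulomb attraction of finitely many nuclei of total charge $Z$. For a small field $\varepsilon>0$, a bound state $\varphi$ of $H$ with energy $E$ becomes a resonance. Its width $\Gamma(\varepsilon)$ is the ionization rate. Our goal is the leading term of $\Gamma$ as $\varepsilon\to0$.

The general statement is Theorem 5.1. We first describe it for the ground state of helium, which is covered by Theorem 6.1.

Let $\kappa^2/2$ be the ionization energy. Project the spatial wave function onto the ground state of $\mathrm{He}^+$ in one variable, and multiply by $\sqrt2$. The result is the Dyson orbital. Far out it behaves, in an averaged sense, like $\mathbf C\,|x|^{\nu-1}e^{-\kappa|x|}$ with $\nu=1/\kappa$. We prove that $\mathbf C\neq0$ and
$$\Gamma(\varepsilon)=2\pi\,\big(|\mathbf C|^2+o(1)\big)\Big(\frac{2\kappa^2}{\varepsilon}\Big)^{2\nu-1}\exp\Big(-\frac{2\kappa^3}{3\varepsilon}\Big).\tag{1.2}$$

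The same formula holds for general atoms and molecules, with $\nu=(Z-N+1)/\kappa$. Then $\mathbf C$ is a vector that also records the state of the ion. Thus electron correlation enters the leading term only through $\kappa$ and $\mathbf C$. As a check, the hydrogen values $\kappa=\nu=1$, $|\mathbf C|^2=1/\pi$ give the known width $4\varepsilon^{-1}e^{-2/(3\varepsilon)}$.

Our approach is related to an idea of Hagedorn and Joye [7]. They find an exponentially small non-adiabatic amplitude at each energy by continuation to a complex eigenvalue crossing. This amplitude depends exponentially on the energy, so it reshapes the energy density of a wave packet. Laplace's method then shows that the outcome is a Gaussian, whatever the incoming shape.

A similar mechanism appears here in the opposite direction. When the field is described by the vector potential $\varepsilon t$, (1.1) is an adiabatic problem. Its eigenvalue meets the continuous spectrum at the imaginary time $i\kappa/\varepsilon$. We reshape the exponentially small energy density of a localized state, near but not at $E$, by the factor $e^{-\kappa(H_\varepsilon-E)/\varepsilon}$. The outcome is a Gaussian for one electron at the exit of the tunnel, times a ground state of the ion. Its energy density follows from Laplace's method, and analytic continuation in the energy then gives $\Gamma$.

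**Remarks**

1. In a field direction for which $\mathbf C=0$, (1.2) is only an upper bound.
2. For ground states with $N\geq3$, the inequality **H1** below is a hypothesis that we do not verify.

Section 2 contains the hypotheses. In Section 3 we define the resonance and estimate states of nearby energy. Section 4 identifies the Gaussian, and Section 5 derives the width. Section 6 treats two electrons. The technical proofs are collected in Section 7.

Formulas of type (1.2) go back to Oppenheimer [13]. They were derived by formal matching for atoms in [17, 3] and for molecules in [19]. The many-electron form, with the Dyson orbital, is due to Tolstikhin, Madsen and Morishita [18]. The use of imaginary time in this setting is due to Perelomov, Popov and Terent'ev [14].

Harrell and Simon [8] proved the formula for hydrogen by separating variables. Helffer and Sjöstrand [9] computed widths of one-body shape resonances, and exact results are known for point interaction models; see [5]. For several electrons, Herbst and Simon [10] proved that the resonances exist. Sigal [16] proved exponentially small upper bounds on the widths; see also Wang [21]. We know of no earlier proof of the asymptotics, or of a matching lower bound, for two or more interacting electrons.

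Several of our tools are borrowed. The decay estimates follow [1, 6], and the spectral deformation is a variant of those in [11, 16, 21]. Path integrals were applied to the decay of eigenfunctions in [4], and the factorization of bound states in the two-cluster region was studied in [12].

## 2. Hypotheses on the Atom or Molecule

Let $H_n$ be the $n$-electron analogue of $H$ on $\mathcal H_n=\bigwedge^nL^2(\mathbb R^3;\mathbb C^2)$, with $H_0=0$. Put $\Sigma_k=\inf\sigma(H_{N-k})$. By the HVZ theorem [15], $\sigma_{\rm ess}(H)=[\Sigma_1,\infty)$. We fix an eigenvalue $E<\Sigma_1$ and set
$$\kappa^2/2=\Sigma_1-E,\qquad Z_*=Z-N+1,\qquad \nu=Z_*/\kappa .$$

**H1:** $\Sigma_k-\Sigma_1>(k-1)\kappa^2/2$ for $k=2,\dots,N$.

Then $\Sigma_1$ is a discrete eigenvalue of $H'=H_{N-1}$. We denote its spectral projection by $P$.

Let $\mathcal G\subset\mathcal H_N$ be a joint eigenspace of a possibly empty commuting family of symmetries. We allow total spin operators and, if the nuclei lie on the field axis, the angular momentum about that axis.

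**H2:** $E$ is a simple eigenvalue of $H|_{\mathcal G}$, with normalized eigenvector $\varphi$.

**H3:** $P\big(\sum_{j<N}z_j\big)P=d_1P$ for some number $d_1$.

**Remarks:**

i) **H1** holds if each later ionization energy exceeds the first. If $\Sigma_2>\Sigma_1$, it also holds for all $E$ close enough to $\Sigma_1$. It keeps the joint tunnelling of several electrons (see [20]) out of the leading term.

ii) **H3** holds if the ground state of the ion is degenerate only through spin. For atoms it also holds if all ground states of the ion have the same parity.

Let $d_0=\langle\varphi,\sum z_j\varphi\rangle$. We shift the origin along the field axis so that $d_0=d_1$, and put
$$X'=\sum_{j<N}z_j-d_1,\qquad X=X'+z_N,\qquad L=H-E-\varepsilon X .$$
Then $PX'P=0$ and $\langle\varphi,X\varphi\rangle=0$. The operator $L$ differs from $H_\varepsilon$ by a real constant. It is essentially self-adjoint on $C_0^\infty$ [15, Section X.5].

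We write $x=x_N$ and $z=z_N$, and regard $\varphi(\cdot,x)$ as a vector in $\mathcal H_{N-1}\otimes\mathbb C^2$. The Dyson orbital is $\Phi(x)=\sqrt N\,P\varphi(\cdot,x)$.

**Lemma 2.1.** *There is a vector $\mathbf C\in\operatorname{Ran}P\otimes\mathbb C^2$ such that, for all $h\in C_c((0,\infty))$,*
$$\lim_{t\to\infty}t^{-1-\nu}\int h(z/t)\,e^{\kappa z}\,\Phi(x)\,dx=\frac{2\pi}{\kappa}\,\mathbf C\int_0^\infty v^\nu h(v)\,dv .\tag{2.1}$$

Suppose $\Phi(x)=(\mathbf C(x/|x|)+o(1))|x|^{\nu-1}e^{-\kappa|x|}$ with a continuous coefficient. Transverse integration then shows that $\mathbf C$ is its value in the field direction $e_1$. If that coefficient is computed about the unshifted origin, it must be multiplied by $e^{-\kappa(d_0-d_1)}$.

Fix $a\in(0,\kappa)$ so small that **H1** remains true with $\kappa+3a$ in place of $\kappa$, and let $b=a/4$. Put
$$\rho_1=\max_j|x_j|,\qquad\rho_2=\sum_j|x_j|-\rho_1,\qquad\rho=\sum_{j<N}|x_j| .$$

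**Lemma 2.2.** *Let $w=\beta\rho_1+\beta'\rho_2$, with $\beta\ge0$ and $0\le\beta'\le\kappa+3a$. Let $\operatorname{Re}\zeta<(\kappa^2-\beta^2)/2$. Then, locally uniformly in these parameters,*
$$\|e^w\psi\|_{H^1}\le C\big(\|e^w(H-E-\zeta)\psi\|+\|\psi\|\big),\qquad\psi\in D(H).$$
*The same holds on $\mathcal H_{N-1}$ for the operator $H'-\Sigma_1$ and $w=\beta'\rho$.*

## 3. The Resonance and Nearby Spectral Subspaces

Fix a compactly supported $f\in\mathcal G$ with $\langle\varphi,f\rangle=1$.

**Proposition 3.1.** *There is $c_0>0$ such that, for small $\varepsilon$, the function $m(\zeta)=\langle f,(L-\zeta)^{-1}f\rangle$ continues from $\operatorname{Im}\zeta>0$ to $|\zeta|<c_0$. There it has the form*
$$m(\zeta)=\frac{\varpi_\varepsilon}{\zeta_\varepsilon-\zeta}+m_1(\zeta).$$
*The function $m_1$ is holomorphic and bounded uniformly in $\varepsilon$, and $\varpi_\varepsilon\to1$. The pole satisfies $\zeta_\varepsilon=O(\varepsilon^2)$ and does not depend on $f$.*

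This pole is the Stark resonance, measured from $E-\varepsilon d_1$. Its width is
$$\Gamma(\varepsilon)=-2\operatorname{Im}\zeta_\varepsilon .$$
Results of this kind are in [10, 16]. We include a proof that respects the Pauli principle.

For $c>0$, let $\Pi$ be the spectral projection of $L|_{\mathcal G}$ for the set
$$\mathcal I=\{\zeta\in\mathbb R:\ \varepsilon^{3/2}\le|\zeta|\le c\},$$
extended by zero on $\mathcal G^\perp$. Define
$$A(\sigma)=\tfrac12\int_0^\sigma(\kappa^2-\tau^2)\,d\tau,\qquad A_0=A(\kappa)=\kappa^3/3 .$$

**Lemma 3.2.** *For every $\eta>0$, if $c$ and $\varepsilon$ are small enough, then*
$$\|e^{-\sigma X}\Pi\|\le e^{-(A(\sigma)-\eta)/\varepsilon},\qquad 0\le\sigma\le\kappa .$$

The loss $\eta$ is harmless, because we apply this bound only to terms with an exponential margin.

We also need an accurate quasimode. Let $w_0=(\kappa-b/2)\rho_1+(\kappa+2a)\rho_2$.

**Lemma 3.3.** *There are $c_1,\theta_1>0$, and functions $u(\zeta)\in\mathcal G\cap D(H)$ and $D(\zeta)\in\mathbb C$ that are holomorphic for $|\zeta|<2c_1$, such that*
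$$(L-\zeta)u=Df+u_\sharp,\qquad\|e^{w_0}u_\sharp\|\le Ce^{-\theta_1/\varepsilon},$$
$$\|e^{w_0}(u-\varphi)\|_{H^1}\le C(\varepsilon+|\zeta|),\qquad D(\zeta)=-\zeta+O(\varepsilon|\zeta|+\varepsilon^2).$$

## 4. Solutions in Imaginary Time

### 4.1 The ionization channel

Let $\mathcal K=L^2(\mathbb R^3_x;\mathcal H_{N-1}\otimes\mathbb C^2)$, and let $\mathcal A$ be the orthogonal projection of $\mathcal K$ onto $\mathcal H_N$. The last electron interacts with the ion through
$$I=V(x)+\sum_{j<N}|x-x_j|^{-1}.$$

For large $R_0$, let $W$ be $I$ times a continuous cutoff with values in $[0,1]$. The cutoff depends only on $|x|$ and $\max_{j<N}|x_j|$, and

- it equals $1$ if $|x|\ge2R_0$ and $\max_{j<N}|x_j|\le|x|/4$;
- it vanishes if $|x|\le R_0$ or $\max_{j<N}|x_j|\ge|x|/2$.

Constants named $C_0$ do not depend on $R_0$; other constants may. We have $|W|\le C_0/R_0$, and $W_1=I-W$ is supported in $\{|x|\le2R_0+4\rho\}$. The channel operator on $\mathcal K$ is
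$$L^c=L-W_1=(H'-\Sigma_1-\varepsilon X')+\big(-\tfrac12\Delta_x-\varepsilon z+\tfrac12\kappa^2\big)+W .$$

This operator is unbounded below. Nevertheless, the Feynman–Kac formula defines $e^{-sL^c}$ on functions that decay faster than every exponential, and this class is preserved. We derive identities on that class and extend them by continuity in the norms
$$\|v\|_-=\|e^{(\kappa-b)z+(\kappa+a)\rho}v\|,\qquad\|v\|_+=\|e^{(\kappa+b/2)|x|+(\kappa+a)\rho}v\| .$$
We evolve up to the time $S=\kappa/\varepsilon$.

**Lemma 4.1.** *Let $R_0$ be large, $0<s\le S$, and $\beta=\kappa-\varepsilon s$. Then*
$$\|e^{\beta X}W_1e^{-sL^c}v\|\le C(1+s^{-1/2})\,e^{-B(\beta)/\varepsilon}\,\|v\|_-,$$
*where $B(\beta)=A_0-A(\beta)+\frac b2(\kappa-\beta)(\kappa+\beta-b)-C_0/R_0$.*

We next assign the outermost electron to the channel. Choose a smooth $\chi_*:\mathbb R\to[0,1]$ that equals $1$ on $[0,\infty)$ and $0$ on $(-\infty,-1]$. Normalize the functions $\prod_j\chi_*(\langle x_i\rangle-\langle x_j\rangle)$ to a partition of unity $J_1,\dots,J_N$, and put $J=J_N$.

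On the support of $J$, all $|x_j|\le|x|+2$. On the support of $1-J$, we have $|x|\le\rho+2$. Since $4b=a$, it follows that
$$\|Jv\|_-\le C\|e^{w_0}v\|,\qquad\|[H,J]v\|_++\|W_1Jv\|_+\le C\|e^{w_0}v\|_{H^1}.\tag{4.1}$$
The last term is estimated with Hardy's inequality. For $v\in\mathcal H_N$, we have $\mathcal AJv=v/N$ and $\mathcal A[H,J]v=0$.

Define
$$r_0=[H,J]\varphi-W_1J\varphi,\qquad G(x)=(2\pi S)^{-3/2}\exp\Big(-\frac1{2S}\Big|x-\frac{\kappa^2}{2\varepsilon}e_1\Big|^2\Big).$$
The Gaussian $G$ is centred at the tunnel exit, and $\|G\|^2=(4\pi S)^{-3/2}$.

**Proposition 4.2.** *Let $R_0$ be large. There are linear maps $\ell_\varepsilon$ into $\operatorname{Ran}P\otimes\mathbb C^2$, with $|\ell_\varepsilon(r)|\le C\|r\|_+$, such that in $L^2$*
$$e^{-SL^c}r=(2S)^\nu e^{-A_0/\varepsilon}\Big(\ell_\varepsilon(r)\otimes G+O\big(\varepsilon^{1/2}|\log\varepsilon|\,\|G\|\,\|r\|_+\big)\Big).$$
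*Moreover, $\ell_\varepsilon(r_0)\to2\pi\kappa^\nu N^{-1/2}\mathbf C$.*

### 4.2 The reshaped state

Put $\Lambda_\varepsilon=2\pi(2\kappa^2/\varepsilon)^\nu e^{-A_0/\varepsilon}$.

**Proposition 4.3.** *If $c$ is small enough, then*
$$D(L)\,e^{-SL}\,\Pi f=\Lambda_\varepsilon\,1_{\mathcal I}(L)\,\big(g_\varepsilon+e_\varepsilon+Lh_\varepsilon\big).\tag{4.2}$$
*Here $g_\varepsilon=\sqrt N\mathcal A(\mathbf C_\varepsilon\otimes G)$, with $\mathbf C_\varepsilon\in\operatorname{Ran}P\otimes\mathbb C^2$ and $\mathbf C_\varepsilon\to\mathbf C$. The errors satisfy $\|e_\varepsilon\|\le C\varepsilon^{1/2}|\log\varepsilon|\,\|G\|$ and $\|h_\varepsilon\|\le C\|G\|$.*

**Proof:** Let $\theta_2=\min\{\theta_1,\,b\kappa(\kappa-b)/2\}$, which does not depend on $R_0$. Choose $\eta$, then $c\le c_1/2$, and $R_0$, so that Lemma 3.2 applies and $\eta+c\kappa+C_0/R_0\le\theta_2/4$.

Duhamel's formula gives
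$$\Theta v:=e^{-SL}\Pi\mathcal Av-\Pi\mathcal Ae^{-SL^c}v=-\int_0^Se^{-(S-s)L}\,\Pi\mathcal AW_1e^{-sL^c}v\,ds .\tag{4.3}$$
Insert $e^{-\beta X}e^{\beta X}$ after $\Pi$, with $\beta=\kappa-\varepsilon s$. By Lemmas 3.2 and 4.1,
$$\|\Theta v\|\le Ce^{-(A_0-\theta_2/2)/\varepsilon}\|v\|_-,\qquad\|W_1e^{-SL^c}v\|\le Ce^{-(A_0+\theta_2/2)/\varepsilon}\|v\|_- .\tag{4.4}$$
So $\Theta$ extends to all $v$ with $\|v\|_-<\infty$. The first expression in (4.3) remains valid when $\|v\|_+<\infty$.

For compactly supported $v\in H^2$, that expression and $L=L^c+W_1$ give
$$(L-\zeta)\Theta v=\Theta(L-\zeta)v+\Pi\mathcal Ae^{-SL^c}W_1v-\Pi\mathcal AW_1e^{-SL^c}v .$$
By (4.1), (4.4) and a cutoff argument, this identity also holds for $v=Ju(\zeta)$. In that case
$$(L-\zeta)v=DJf+[H,J]u+Ju_\sharp .$$
We use the first expression in (4.3) for the first two terms, and (4.4) for the third. Uniformly for $|\zeta|=c_1$, we obtain
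$$(L-\zeta)\Theta Ju(\zeta)=N^{-1}D(\zeta)\,e^{-SL}\Pi f-\Pi\mathcal Ae^{-SL^c}r(\zeta)+O\big(e^{-(A_0+\theta_2/2)/\varepsilon}\big),$$
where $r(\zeta)=DJf+[H,J]u-W_1Ju$.

All terms lie in $\operatorname{Ran}\Pi$. Multiply by $(\zeta-L)^{-1}/(2\pi i)$ and integrate over $|\zeta|=c_1$. The left side vanishes by Cauchy's theorem.

Write $r(\zeta)=r(0)+\zeta\tilde r(\zeta)$. By Lemma 3.3 and (4.1), $\|r(0)-r_0\|_+=O(\varepsilon)$ and $\|\tilde r\|_+=O(1)$. Under the contour integral, the factor $\zeta$ may be replaced by $L$. Hence
$$D(L)e^{-SL}\Pi f=N\Pi\mathcal Ae^{-SL^c}r(0)+L\tilde h+O\big(e^{-(A_0+\theta_2/2)/\varepsilon}\big),$$
with $\tilde h\in\operatorname{Ran}\Pi$ and $\|\tilde h\|\le C\sup_{|\zeta|=c_1}\|e^{-SL^c}\tilde r(\zeta)\|$.

The symmetries that define $\mathcal G$ commute with $J$, $W$, $L^c$ and $\mathcal A$. So $\mathcal Ae^{-SL^c}r(0)\in\mathcal G$, and $\Pi$ acts on this vector as $1_{\mathcal I}(L)$. Proposition 4.2 now gives (4.2). ∎

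## 5. Asymptotics of the Width

We can now state the main result.

**Theorem 5.1.** *Assume **H1**, **H2** and **H3**, and let $\mathbf C$ be given by (2.1). Then, as $\varepsilon\to0$,*
$$\Gamma(\varepsilon)=2\pi\,\big(|\mathbf C|^2+o(1)\big)\Big(\frac{2\kappa^2}{\varepsilon}\Big)^{2Z_*/\kappa-1}\exp\Big(-\frac{2\kappa^3}{3\varepsilon}\Big).$$

The proof uses two more lemmas. The first computes the energy density of the Gaussian. The second recovers a holomorphic function from its real values.

**Lemma 5.2.** *Let $\sigma_\varepsilon(\Omega)=8\pi^2S^2\,\|1_\Omega(L/\varepsilon)g_\varepsilon\|^2$. These measures are bounded on intervals of length one, uniformly in $\varepsilon$ and in the interval. They converge vaguely to $|\mathbf C|^2d\lambda$.*

**Lemma 5.3.** *Given $M,c>0$, there are $M'>0$ and an entire function $K$, rapidly decreasing in horizontal strips and with $\int K=1$, that have the following property. If $k$ is holomorphic with $|k|\le e^{M/\varepsilon}$ for $|\lambda|<2c/\varepsilon$, then for complex $|\lambda_0|\le1$,*
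$$k(\lambda_0)=\int_{-c/\varepsilon}^{c/\varepsilon}K(\lambda-\lambda_0)\,e^{-M'\varepsilon(\lambda-\lambda_0)^2}k(\lambda)\,d\lambda+O(e^{-1/\varepsilon}).$$

**Proof of Theorem 5.1:** Take $c\le c_0/2$ as in Proposition 4.3. By Proposition 3.1,
$$\gamma(\zeta)=\frac1{2i}(\zeta-\zeta_\varepsilon)(\zeta-\overline{\zeta_\varepsilon})\Big(m(\zeta)-\overline{m(\bar\zeta)}\Big)$$
is holomorphic and uniformly bounded for $|\zeta|<c_0$. It satisfies $\gamma(\zeta_\varepsilon)=\varpi_\varepsilon\Gamma/2$. If $\mu_f$ is the spectral measure of $L$ in the state $f$, Stone's formula gives
$$\gamma(\zeta)\,d\zeta=\pi|\zeta-\zeta_\varepsilon|^2d\mu_f(\zeta)\qquad\text{on }(-c_0,c_0).$$

Put
$$\gamma_0=\pi(2\kappa^2/\varepsilon)^{2\nu-1}e^{-2A_0/\varepsilon},\qquad k_\varepsilon(\lambda)=\gamma(\varepsilon\lambda)\,e^{-2\kappa\lambda}/\gamma_0 .$$
Then $k_\varepsilon\ge0$ on the real axis, and $k_\varepsilon$ satisfies the hypothesis of Lemma 5.3 for some $M$. Since $\zeta_\varepsilon/\varepsilon\to0$, it suffices to prove that $k_\varepsilon(\zeta_\varepsilon/\varepsilon)\to|\mathbf C|^2$.

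On $\mathcal I$ we have $|\zeta-\zeta_\varepsilon|=(1+O(\varepsilon^{1/2}))|D(\zeta)|$. Also $\pi\Lambda_\varepsilon^2/(\varepsilon\gamma_0)=8\pi^2S^2$. So (4.2) gives, for Borel sets $\Omega\subset\mathcal I/\varepsilon$,
$$\int_\Omega k_\varepsilon\,d\lambda=(1+O(\varepsilon^{1/2}))\;8\pi^2S^2\,\big\|1_\Omega(L/\varepsilon)(g_\varepsilon+e_\varepsilon+Lh_\varepsilon)\big\|^2 .$$
Note that $S^2\|G\|^2=O(\varepsilon^{-1/2})$. If $\Omega\subset[-U,U]$, it follows that
$$S^2\big\|1_\Omega(L/\varepsilon)(e_\varepsilon+Lh_\varepsilon)\big\|^2\le C\big(\varepsilon^{1/2}|\log\varepsilon|^2+\varepsilon^{3/2}U^2\big).$$
By Lemma 5.2, the measures $1_{\mathcal I/\varepsilon}\,k_\varepsilon\,d\lambda$ therefore converge vaguely to $|\mathbf C|^2d\lambda$. Their mass on $[n,n+1]$ is at most $C(1+n^2)$.

It remains to control the excluded interval $|\lambda|<\varepsilon^{1/2}$. Lemma 5.3 gives
$$\sup_{|\lambda|\le1}|k_\varepsilon|\le C+C\varepsilon^{1/2}\sup_{|\lambda|\le1}|k_\varepsilon| .$$
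Hence this supremum is bounded, and the excluded interval contributes $O(\varepsilon^{1/2})$ to the integral in that lemma. Taking $\lambda_0=\zeta_\varepsilon/\varepsilon$, we conclude that $k_\varepsilon(\lambda_0)\to|\mathbf C|^2\int K=|\mathbf C|^2$. ∎

## 6. Ground States with Two Electrons

**Theorem 6.1.** *Let $N=2$, with any arrangement of nuclei, and assume $E=\inf\sigma(H)<\Sigma_1$. Then **H1**–**H3** hold, and $\mathbf C\ne0$ for every direction of the field. Hence (1.2) gives the exact leading term of the width.*

**Proof:** Here $\Sigma_2=0$, and $E>2\Sigma_1$ because the repulsion is positive. This is **H1**. The spatial ground states $\varphi_0(x',x)$ of $H$ and $\varphi_1(x')$ of $H'$ are unique and positive. This gives **H2**, with $\mathcal G=\mathcal H_2$, and **H3**.

For the lower bound we use a geometric mean, as in [2]. By Jensen's inequality,
$$|\Phi(x)|/\sqrt2=\int\varphi_1\varphi_0\,dx'\ \ge\ F(x):=\exp\int\varphi_1^2\log(\varphi_0/\varphi_1)\,dx' .$$

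The function $\omega=\log\varphi_0$ has a bounded gradient. Indeed, after the usual Lipschitz cusp factor is removed, $\varphi_0$ solves an elliptic equation with bounded coefficients. The Harnack and interior gradient estimates then apply.

Average the equation
$$-\tfrac12(\Delta\omega+|\nabla\omega|^2)+V(x')+I=E$$
against $\varphi_1^2\,dx'$. After an integration by parts, the $x'$-derivatives and $V(x')$ contribute at most $\int(\tfrac12|\nabla\varphi_1|^2+V\varphi_1^2)=\Sigma_1$. We apply Jensen's inequality to $|\nabla_x\omega|^2$ and obtain, in the sense of distributions,
$$\big(-\tfrac12\Delta+\bar I+\tfrac12\kappa^2\big)F\ge0,\qquad\bar I=\int\varphi_1^2I\,dx'=-\frac{Z_*}{|x|}+O(|x|^{-2}).$$

Outside a large ball, $|x|^{\nu-1}(1+|x|^{-1/2})e^{-\kappa|x|}$ is a subsolution of this equation. The maximum principle shows that $F$ dominates a positive multiple of it. Since $\Phi$ is a positive function times a fixed vector, (2.1) gives $\mathbf C\neq0$. ∎

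## 7. Technicalities

We begin with a localization inequality. Let $\chi_0^2+\chi_1^2=1$ be smooth radial functions, with $\chi_0=1$ for $|x|\le1/2$ and $\chi_0=0$ for $|x|\ge1$. For a set $\mathcal S$ of electrons, put
$$\chi_{\mathcal S}=\prod_{j\in\mathcal S}\chi_1(x_j/R)\prod_{j\notin\mathcal S}\chi_0(x_j/R),\qquad\chi=\chi_\emptyset .$$
Let $n_R$ be the number of $j$ with $|x_j|>R$. Then $n_R\le|\mathcal S|$ on the support of $\chi_{\mathcal S}$.

Apply the IMS localization formula. In each term, drop the kinetic energy and the repulsion of the electrons in $\mathcal S$, and bound their attraction by $C/R$. The function $\chi_{\mathcal S}\psi$ is antisymmetric in the remaining electrons. So, if $0=t_0\le t_1\le\dots\le t_N$ and $U\le t_{n_R}$, then
$$\langle\psi,(H-U)\psi\rangle\ge\langle\chi\psi,H\chi\psi\rangle+\min_{k\ge1}(\Sigma_k-t_k)\big(\|\psi\|^2-\|\chi\psi\|^2\big)-\frac CR\|\psi\|^2 .\tag{7.1}$$
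The same holds for $H'$, with $\Sigma_{k+1}$ in place of $\Sigma_k$. We combine (7.1) with Agmon's identity for Lipschitz weights,
$$\operatorname{Re}\langle e^{2\omega}\psi,H\psi\rangle=\langle e^\omega\psi,(H-\tfrac12|\nabla\omega|^2)e^\omega\psi\rangle .\tag{7.2}$$

**Proof of Lemma 2.2:** Replace each $|x_j|$ in $w$ by $(|x_j|-R)_+$, and truncate the result at a large height. This weight $\omega$ vanishes on the support of $\chi$. It satisfies $\frac12|\nabla\omega|^2\le t_{n_R}$, with $t_k=\frac12\beta^2+\frac12(k-1)\beta'^2$ for $k\geq1$.

By the choice of $a$, $\Sigma_k-t_k\ge\Sigma_1-\beta^2/2>E+\operatorname{Re}\zeta$. For large $R$, (7.1) and (7.2) therefore give
$$\|e^\omega\psi\|^2\le C\|e^\omega\psi\|\,\|e^\omega(H-E-\zeta)\psi\|+C\|\psi\|^2 .$$
The gradient is then bounded by (7.2), and we remove the truncation. For $H'$, use $t_k=k\beta'^2/2<\Sigma_{k+1}-\Sigma_1$. ∎

**Proof of Proposition 3.1:** Let $R=\varepsilon^{-1/2}$. Choose a smooth $v$ with $v=0$ on $(-\infty,R]$, $v'=1$ on $[2R,\infty)$, $0\le v'\le1$, and $v^{(k)}=O(R^{1-k})$.

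For small real $\theta$, the maps $z_j\mapsto z_j+\theta v(z_j)$ induce a unitary operator that preserves $\mathcal G$ and fixes $f$. Let $L(\theta)$ be the transformed operator. Up to real constants, it consists of the following terms, which are analytic in $\theta$:

- the transverse kinetic energy, and $-\frac12\partial_{z_j}(1+\theta v')^{-2}\partial_{z_j}+O(\theta R^{-2})$;
- the attraction $V(x_j)+O(\theta/R)$;
- the repulsion $|x_i-x_j|^{-1}\big(1+s(2\theta t+\theta^2t^2)\big)^{-1/2}$, with functions $s,t$ that take values in $[0,1]$;
- the field terms $-\varepsilon(z_j+\theta v(z_j))$.

Let $\theta$ be small, with $\vartheta=\operatorname{Im}\theta>0$, and put $\mu=3/\vartheta$. Inspection of these terms gives three facts.

(a) $\operatorname{Im}L(\theta)\le C\vartheta$.

(b) $(1+i\mu)L(\theta)$ is a closed sectorial form on $\{\psi\in H^1:|z_j|^{1/2}\psi\in L^2\text{ for all }j\}$. This uses $-z+(3-\operatorname{Re}\theta)v\ge|z|-CR$.

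(c) $\operatorname{Re}\,(1+i\mu)L(i\vartheta)\ge H-E-C\varepsilon^{1/2}$. Indeed, multiplying the kinetic and repulsion factors by $1+i\mu$ gives numbers whose real part is at least $1$.

Fix $\zeta$ with large imaginary part. By (a) and (b), $\langle f,(L(\theta)-\zeta)^{-1}f\rangle$ is holomorphic in $\theta$ in an upper half disc, and the resolvents are uniformly bounded. For $\psi\in C_0^\infty$, $L(\theta)\psi$ is continuous in $\theta$, and $C_0^\infty$ is a core when $\theta$ is real. So the matrix element extends continuously to real $\theta$, where it equals $m(\zeta)$. By Schwarz reflection, it equals $m(\zeta)$ throughout the half disc.

Now fix $\theta=i\vartheta$. Let $P_0$ project onto the eigenvectors of $H|_{\mathcal G}$ with eigenvalues at most $E$. By (c), the compression of $L(\theta)-\zeta$ to $\mathcal G\ominus\operatorname{Ran}P_0$ has a uniformly bounded inverse in a half plane $\operatorname{Re}\zeta-\mu\operatorname{Im}\zeta<g_0$, with $g_0>0$.

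Put $T=L(\theta)-(H-E)$. The exponential decay of the eigenvectors gives $\|TP_0\|+\|P_0T\|=O(\varepsilon)$. Also $\langle\varphi,T\varphi\rangle=O(\varepsilon^2)$, because $\langle\varphi,X\varphi\rangle=0$. The Schur complement on $\operatorname{Ran}P_0$ is
$$P_0(H-E-\zeta+T)P_0+O(\varepsilon^2).$$
Its determinant has exactly one zero $\zeta_\varepsilon$ in a fixed small disc. This zero is simple and is $O(\varepsilon^2)$.

The block inversion formula gives $\varpi_\varepsilon=1+O(\varepsilon)$ and a uniform bound for $m$ on the boundary of the disc. The maximum principle then bounds $m_1$. ∎

**Proof of Lemma 3.2:** Split $[0,\kappa]$ into intervals of length at most a small $\eta'$. Consider one of them, $[\sigma_1,\sigma_2]$, and put $\bar\sigma=\sigma_2+\eta'$. Let $\psi_j$ be the finitely many orthonormal eigenvectors of $H|_{\mathcal G}$ with eigenvalues $E_j<\Sigma_1-\bar\sigma^2/2$.

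For large $R$ and $n$, define
$$\tilde X=\max\Big\{-n,\ \sum_j\operatorname{sgn}(z_j)(|z_j|-R)_+\Big\},\qquad\omega=-\sigma\tilde X .$$
Then $\tilde X=0$ on the support of $\chi$, $|\nabla\tilde X|^2\le n_R$, and $X-C_R\le\tilde X\le\sum|z_j|$. For $\sigma>0$ in the interval, (7.1), (7.2) and **H1** give
$$\varepsilon\langle e^\omega\psi,\tilde Xe^\omega\psi\rangle\ge\Big(\frac{\kappa^2-\bar\sigma^2}2-\frac CR-\varepsilon C_R\Big)\|e^\omega\psi\|^2-C\sum_j|\langle\psi_j,\chi\psi\rangle|^2-\|e^\omega\psi\|\,\|e^\omega L\psi\| .$$
We first obtain this on a core. It extends to $\psi\in D(L)\cap\mathcal G$, because $e^\omega$ and $\tilde Xe^\omega$ are bounded.

Let $M(\sigma)=\|e^\omega\Pi\|$, and let $\psi\in\operatorname{Ran}\Pi$ be a unit vector. Then $\|e^\omega L\psi\|\le cM$. By Lemma 2.2, $|\langle(1-\chi)\psi_j,\psi\rangle|\le o(1)M$ as $R\to\infty$. To estimate $\langle\psi_j,\psi\rangle$ we distinguish two cases.

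- If $E_j\ne E$, we use $(L+E-E_j)\psi_j=-\varepsilon X\psi_j$. For small $c$, the inverse of $L+E-E_j$ on $\operatorname{Ran}\Pi$ is uniformly bounded. Hence $|\langle\psi_j,\psi\rangle|\le C\varepsilon M$.
- If $\psi_j=\varphi$, let $\varphi'=(H-E)^{-1}X\varphi$, with the reduced resolvent. Then $L(\varphi+\varepsilon\varphi')=-\varepsilon^2X\varphi'$ and $\|L^{-1}\Pi\|\le\varepsilon^{-3/2}$. Hence $|\langle\varphi,\psi\rangle|\le C\varepsilon^{1/2}M$.

Choose $R$ large, and then $c$ and $\varepsilon$ small. The function $y(\sigma)=\|e^\omega\psi\|^2$ then satisfies
$$\varepsilon y'\le-(\kappa^2-\bar\sigma^2)\,y+\eta'M^2 .$$
We integrate, take the supremum over $\psi$, and apply Gronwall's lemma. This gives
$$M(\sigma)^2\le M(\sigma_1)^2\,e^{-(\kappa^2-\bar\sigma^2-\eta')(\sigma-\sigma_1)/\varepsilon}.$$
Now combine the intervals, use $M(0)\le1$, and let $n\to\infty$. The exponent differs from $A(\sigma)$ by $O(\eta')$. ∎

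**Proof of Lemma 3.3:** Let $Q=1-|f\rangle\langle\varphi|$, and let $\mathcal R(\zeta)$ be the inverse of $H-E-\zeta$ on $\mathcal G\ominus\varphi$. The vector $u_0=\varphi+\zeta\mathcal RQ\varphi$ solves $(H-E-\zeta)u_0=-\zeta f$. Put
$$u=\sum_{n=0}^{n_0}(\varepsilon\mathcal RQX)^nu_0 .$$
The stated equation then holds with
$$D=-\zeta-\varepsilon\langle\varphi,Xu\rangle,\qquad u_\sharp=-\varepsilon QX(\varepsilon\mathcal RQX)^{n_0}u_0 .$$

Let $w_t$, $0\le t\le1$, interpolate linearly between $w_0$ and $w_1=(\kappa-b/4)\rho_1+(\kappa+3a)\rho_2$. For small $c_1$, Lemma 2.2 shows that $\mathcal RQ$ is uniformly bounded from $e^{-w_t}L^2$ to $e^{-w_t}H^1$. Also $|X|e^{w_{t'}-w_t}\le C/(t-t')$ for $t'<t$.

Using $n$ equal steps, we get $\|e^{w_0}(\mathcal RQX)^nu_0\|_{H^1}\le C(Cn)^n$. The residual is bounded in the same way. We choose $n_0+1$ to be the integer part of $1/(eC\varepsilon)$. The estimate on $D$ follows from $\langle\varphi,X\varphi\rangle=0$. ∎

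The next lemma controls the ion. For a large fixed $R_1$, put
$$\varrho=\sum_{j<N}(|x_j|-R_1)_+,\qquad\|\xi\|_s=\|e^{(\kappa+a-\varepsilon s)\varrho}\xi\| .$$
We allow $\varepsilon=0$, and always assume $\varepsilon s\le\kappa$.

**Lemma 7.1.** *Let $w(s)$ be a real symmetric function of $x_1,\dots,x_{N-1}$ with $|w|\le C_0/R_0$. Put $\alpha(s)=\|e^{(\kappa+a)\varrho}w(s)P\|$. Suppose*
$$\xi'=-(H'-\Sigma_1-\varepsilon X'+w)\xi,$$
*and write $p=P\xi$ and $\xi^\perp=\xi-p$. For large $R_0$ and small $\varepsilon$, there is a constant $g>0$ such that*
$$|p'|\le C_0\alpha\|\xi\|_s+C_0\varepsilon\|\xi^\perp\|_s,\qquad\frac d{ds}\|\xi^\perp\|_s\le-g\|\xi^\perp\|_s+C_0(\varepsilon+\alpha)|p| .\tag{7.3}$$
*Consequently, $\|\xi(s)\|_s\le C_0\exp\big(C_0\int_{s'}^s\alpha\big)\|\xi(s')\|_{s'}$ for $s'\le s$.*

**Proof:** By Lemma 2.2, $P$ and $X'P$ are bounded into all the weighted spaces. The first inequality follows from $p'=\varepsilon PX'\xi^\perp-Pw\xi$.

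For the second, apply (7.1) and (7.2) to $H'$ with $R=R_1$. The weight equals $1$ on the support of $\chi$. Also $\|P\chi\xi^\perp\|\le o(1)\|\xi^\perp\|$ as $R_1\to\infty$. So **H1** and the gap of $H'$ show that, for large $R_1$, the operator $H'-\Sigma_1$ contributes at most $-2g\|\xi^\perp\|_s$.

The decrease of the weight absorbs the field term, since $X'\le\varrho+C_0$. The remaining terms that contain $\xi^\perp$ are $O(\varepsilon+R_0^{-1})\|\xi^\perp\|_s$, and those that contain $p$ are $O(\varepsilon+\alpha)|p|$. The last assertion follows from Gronwall's lemma for $|p|+\|\xi^\perp\|_s$. ∎

**Proof of Lemma 4.1:** Use the weight $\omega_s=(\beta-b)z+(\beta+a)\varrho$, with $\beta=\kappa-\varepsilon s$. If $W=0$, the evolution is a tensor product. The ion factor is bounded by Lemma 7.1 with $w=0$. After conjugation, the generator of the other factor is
$$\tfrac12\Delta-(\beta-b)\partial_z-\tfrac12\big(\kappa^2-(\beta-b)^2\big).$$
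We add $W$ by a Dyson series and obtain
$$\|e^{\omega_s}e^{-sL^c}v\|\le C\exp\Big(\frac{C_0s}{R_0}-\frac1{2\varepsilon}\int_\beta^\kappa\big(\kappa^2-(\tau-b)^2\big)d\tau\Big)\|v\|_-\le Ce^{-B(\beta)/\varepsilon}\|v\|_- .$$

Over a last time step $t=\min(s,1)$, the evolution maps $e^{-\omega_{s-t}}L^2$ to $e^{-\omega_s}H^1$ with norm $O(t^{-1/2})$. To see this, note that the heat kernel with the linear potential is a Gaussian times $e^{\varepsilon t(X(\mathbf x)+X(\mathbf y))/2}$, up to a bounded factor. The change of weight absorbs this exponential. The Coulomb terms are added by a Dyson series and Hardy's inequality.

Finally, $\beta X\le\omega_s+C$ on the support of $W_1$, and $W_1$ is bounded from $H^1$ to $L^2$. ∎

**Proof of Proposition 4.2 and Lemma 2.1:** Let $B_s$ be Brownian motion in $\mathbb R^3$. Put
$$Y_s=y+q(s)e_1+B_s,\qquad q(s)=\kappa s-\varepsilon s^2/2\ \ge\ \kappa s/2 .$$
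Let $\xi(s)$ solve the equation of Lemma 7.1 with
$$\xi(0)=r(\cdot,y),\qquad w(s)=W(\cdot,Y_s)+1_{s\ge R_0}\,Z_*/q(s).$$
For a random vector $\eta$ that depends on $y$, let $\mathcal T\eta$ be the density of the vector measure
$$\Omega\mapsto\int e^{\kappa y_1}\,\mathbb E\big[1_\Omega(Y_S)\,\eta\big]\,dy .$$

We conjugate by $e^{(\kappa-\varepsilon s)z}$ and use the Feynman–Kac formula in the variable $x$. This gives
$$e^{-SL^c}r=e^{-A_0/\varepsilon}\exp\Big(\int_{R_0}^S\frac{Z_*\,ds}{q(s)}\Big)\mathcal T\xi(S)=e^{-A_0/\varepsilon}\Big(\frac{2S}{R_0}\Big)^\nu\Big(1-\frac{\varepsilon R_0}{2\kappa}\Big)^\nu\mathcal T\xi(S).\tag{7.4}$$

*Estimates along paths.* Let $\tau=\sup\{s:|B_s|\ge\kappa s/8\}$. The exponential martingale inequality gives $\mathbb P(\tau>s)\le6e^{-\kappa^2s/384}$. Put $\tau_*=\tau+R_0+8(|y|+R_0)/\kappa$.

For $s>\tau_*$ we have $|Y_s|\ge q(s)/2\ge2R_0$. For $|x|\ge2R_0$ we have $|W+Z_*/|x||\le C(1+\rho)|x|^{-2}$. Hence
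$$\alpha(s)\le\frac{C_0}{R_0}\,1_{s\le\tau_*}+C\,\frac{1+|y|+|B_s|}{s^2}\,1_{s>\tau_*}.$$

The variable $\int_1^\infty|B_s|s^{-2}ds$ has all exponential moments. This follows from Jensen's inequality for the measure $\frac12s^{-3/2}ds$. So, for large $R_0$,
$$\big\|e^{C_0\int\alpha}\big\|_{L^4(\mathbb P)}\le Ce^{b|y|/8},\qquad\|\alpha(s)\|_{L^4(\mathbb P)}\le C(1+|y|)^2\langle s\rangle^{-3/2}.$$

Define $[\![\eta]\!]=\int e^{\kappa y_1}(1+|y|)\,\|\eta\|_{L^2(\mathbb P)}\,dy$, and assume $\|r\|_+\le1$. Lemma 7.1 and Hölder's inequality give, for $s\le S$,
$$[\![\xi(s)]\!]\le C,\qquad[\![\xi^\perp(s)]\!]\le C\big(\varepsilon+\langle s\rangle^{-3/2}\big),\qquad[\![p'(s)]\!]\le C\langle s\rangle^{-3/2}.\tag{7.5}$$
The last bound uses $\varepsilon^2\le C\langle s\rangle^{-3/2}$.

*Passage to the Gaussian.* The density of $Y_S$ is $G(\cdot-y)$, which is bounded by $C\|G\|^2$. Duality and the Cauchy–Schwarz inequality give $\|\mathcal T\eta\|\le C\|G\|\,[\![\eta]\!]$.

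Put $\bar\eta=\int e^{\kappa y_1}\mathbb E\eta\,dy$. If $\eta$ depends only on the path up to time $s$, then
$$\|\mathcal T\eta-\bar\eta\otimes G\|\le C\sqrt{\varepsilon\langle s\rangle}\;\|G\|\,[\![\eta]\!].\tag{7.6}$$
For $s\ge S/2$ this follows from the previous bound. For $s<S/2$, condition on the path up to time $s$. The density of $Y_S$ is then a Gaussian of variance $S-s$, shifted by $y+B_s$. It differs from $G$ in $L^2$ by at most $C\|G\|\big(|y+B_s|S^{-1/2}+s/S\big)$, which gives (7.6).

We apply these bounds to
$$\xi(S)=\xi^\perp(S)+p(0)+\int_0^Sp'(s)\,ds .$$
Since $\int_0^S\langle s\rangle^{-1}ds=O(|\log\varepsilon|)$, we get
$$\mathcal T\xi(S)=\bar p(S)\otimes G+O\big(\varepsilon^{1/2}|\log\varepsilon|\,\|G\|\big).$$
Together with (7.4), this is the first assertion of the proposition.

For fixed $s$, $\bar p(s)$ is continuous at $\varepsilon=0$, by Duhamel's formula and dominated convergence. The bound on $p'$ in (7.5) is integrable and uniform in $\varepsilon$. So $\ell_\varepsilon(r_0)\to\ell:=R_0^{-\nu}\bar p_0(\infty)$, where the index $0$ refers to $\varepsilon=0$ and $r=r_0$.

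*Identification of the constant.* Let $L^c_0$ be the channel operator at $\varepsilon=0$. It is strictly positive for large $R_0$, and $L_0^cJ\varphi=r_0$. Hence $J\varphi=\int_0^\infty e^{-sL_0^c}r_0\,ds$. The Feynman–Kac formula now gives
$$\int h(z/t)\,e^{\kappa z}PJ\varphi\,dx=\int_0^\infty\max(1,s/R_0)^\nu\int e^{\kappa y_1}\,\mathbb E\big[h(Y_s^1/t)\,p_0(s)\big]\,dy\,ds .$$

Substitute $s=tv$. Then $Y_s^1/t\to\kappa v$ and $p_0(s)\to p_0(\infty)$. Values of $v$ outside a compact subset of $(0,\infty)$ give an exponentially small contribution, by Gaussian tail bounds and the spare exponential decay in $y$. Thus the right side, divided by $t^{1+\nu}$, tends to
$$\kappa^{-1-\nu}\,\ell\int v^\nu h(v)\,dv .$$

We may replace $J$ by $1$ on the left, because $|P(1-J)\varphi(\cdot,x)|\le Ce^{-(\kappa+a)|x|}\|\varphi(\cdot,x)\|$. This proves (2.1), with $2\pi\mathbf C=\sqrt N\kappa^{-\nu}\ell$. ∎

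**Proof of Lemma 5.2:** Let $h_0=-\frac12\Delta_x-\varepsilon z+\frac12\kappa^2$ and $G_t=e^{-ith_0/\varepsilon}G$. For bounded $t$, this is a Gaussian of width $O(\varepsilon^{-1/2})$ centred at $(\kappa^2+t^2)e_1/(2\varepsilon)$. In Fourier variables,
$$\langle G,G_t\rangle=(2\pi)^{-3}\int e^{-S(p^2+(p-te_1)^2)/2}\exp\Big(-\frac i{2\varepsilon}\int_0^t(p-t'e_1)^2dt'\Big)dp .$$
Its modulus is at most $\|G\|^2e^{-St^2/4}$. For $t=O(\varepsilon^{1/2})$, it equals this bound times $1+o(1)$.

With the reduced resolvent, put
$$\mathbf C^\sharp=\mathbf C_\varepsilon+\varepsilon(H'-\Sigma_1)^{-1}X'\mathbf C_\varepsilon,\qquad\phi(t)=\int_0^t\frac{2Z_*\,dt'}{\kappa^2+t'^2}.$$
Then $(H'-\Sigma_1-\varepsilon X')\mathbf C^\sharp=O(\varepsilon^2)$. The exponential decay of $\mathbf C^\sharp$ gives
$$\|(I+\varepsilon\phi')\,\mathbf C^\sharp\otimes G_t\|=O(\varepsilon^{3/2})\|G\| .$$
By Duhamel's formula, for bounded $t$,
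$$e^{-itL/\varepsilon}g_\varepsilon=e^{i\phi(t)}\sqrt N\mathcal A(\mathbf C_\varepsilon\otimes G_t)+O(\varepsilon^{1/2})\|G\| .$$
In scalar products of these vectors, the exchange terms are exponentially small.

Let $\Psi(\lambda)=\int e^{-i\lambda t}\psi(t)\,dt$, with $\psi\in C_0^\infty$. Laplace's method in the time difference gives
$$\|\Psi(L/\varepsilon)g_\varepsilon\|^2=\Big(|\mathbf C|^2\int|\psi|^2dt+o(1)\Big)\|G\|^2\sqrt{4\pi/S}.$$
The error in the evolution is negligible here, since $\varepsilon^{1/2}\ll S^{-1/4}$. By Plancherel's theorem, this says that $\int|\Psi|^2d\sigma_\varepsilon\to|\mathbf C|^2\int|\Psi|^2d\lambda$.

The modulus bound on $\langle G,G_t\rangle$ gives an upper bound that is uniform over all translates of $\Psi$. This proves the bound on unit intervals. By polarization and density, every vague limit of $\sigma_\varepsilon$ equals $|\mathbf C|^2d\lambda$. ∎

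**Proof of Lemma 5.3:** Let $\hat K\in C_0^\infty$ equal $1$ on $[-T,T]$, and put $K(\lambda)=(2\pi)^{-1}\int e^{i\lambda t}\hat K(t)\,dt$. An integration by parts gives
$$K(\lambda)=\frac{K_+(\lambda)-K_-(\lambda)}{2\pi i\lambda},\qquad K_\pm(\lambda)=\mp\int_{\pm t>T}e^{i\lambda t}\hat K'(t)\,dt .$$
Here $K_\pm(0)=1$, and $|K_\pm(\lambda)|\le Ce^{-T|\operatorname{Im}\lambda|}$ for $\pm\operatorname{Im}\lambda\ge-1$.

Move the contour of the $K_\pm$ term to the other three sides of the rectangle with base $[-c/\varepsilon,c/\varepsilon]$ and height $\pm c/(2\varepsilon)$. The pole at $\lambda_0$ contributes $k(\lambda_0)$. The vertical sides contribute $O(e^{(M-3M'c^2/4)/\varepsilon})$, and the horizontal sides contribute $O(e^{(M+M'c^2/4-Tc/2)/\varepsilon})$. We choose $M'$ large, and then $T$. ∎

## References

[1] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press, 1982.

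[2] R. Ahlrichs, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, J. D. Morgan III, Phys. Rev. A **23** (1981), 2106.

[3] M. V. Ammosov, N. B. Delone, V. P. Krainov, Sov. Phys. JETP **64** (1986), 1191.

[4] R. Carmona, B. Simon, Commun. Math. Phys. **80** (1981), 59.

[5] O. Costin, R. D. Costin, J. L. Lebowitz, *Nonperturbative time dependent solution of a simple ionization model*, arXiv:1706.07129.

[6] P. Deift, W. Hunziker, B. Simon, E. Vock, Commun. Math. Phys. **64** (1978), 1.

[7] G. A. Hagedorn, A. Joye, *Determination of non-adiabatic scattering wave functions in a Born–Oppenheimer model*, arXiv:math-ph/0406041.

[8] E. Harrell, B. Simon, Duke Math. J. **47** (1980), 845.

[9] B. Helffer, J. Sjöstrand, *Résonances en limite semi-classique*, Mém. Soc. Math. France **24–25** (1986).

[10] I. W. Herbst, B. Simon, Commun. Math. Phys. **80** (1981), 181.

[11] W. Hunziker, Ann. Inst. H. Poincaré Phys. Théor. **45** (1986), 339.

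[12] E. H. Lieb, B. Simon, Adv. Appl. Math. **1** (1980), 324.

[13] J. R. Oppenheimer, Phys. Rev. **31** (1928), 66.

[14] A. M. Perelomov, V. S. Popov, M. V. Terent'ev, Sov. Phys. JETP **24** (1967), 207.

[15] M. Reed, B. Simon, *Methods of Modern Mathematical Physics*, Vols. II and IV, Academic Press, 1975 and 1978.

[16] I. M. Sigal, Commun. Math. Phys. **119** (1988), 287.

[17] B. M. Smirnov, M. I. Chibisov, Sov. Phys. JETP **22** (1966), 585.

[18] O. I. Tolstikhin, L. B. Madsen, T. Morishita, Phys. Rev. A **89** (2014), 013421.

[19] X. M. Tong, Z. X. Zhao, C. D. Lin, Phys. Rev. A **66** (2002), 033402.

[20] D. I. Tyurin, V. V. Strelkov, S. V. Popruzhenko, *Collective tunnel ionization in atomic systems*, arXiv:2608.03998.

[21] X. P. Wang, Ann. Inst. H. Poincaré Phys. Théor. **52** (1990), 1.
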